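\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Td}{{\mathbb T^d}}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\bx}{\mathbf x}
\newcommand{\del}{\partial}
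\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator*{\osc}{osc}

\title[Hamilton--Jacobi equations with local dependence on the density]{A comparison principle for Hamilton--Jacobi equations in the Wasserstein space with local dependence on the density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove comparison, existence and regularity for viscosity solutions of Hamilton--Jacobi equations on the space of probability measures whose Hamiltonian depends on the pointwise values of the density. The Hamiltonian may be nonconvex and of quadratic growth in the gradient, and merely measurable in space. On sets of bounded densities the diffusion may also be nonlinear. The class contains, in every dimension, the equation of macroscopic fluctuation theory for the exclusion process and equations of mean field control with congestion. The penalization used to double the variables is obtained from an auxiliary control problem, which is estimated by duality with a parabolic equation with measurable coefficients. We also prove, without convexity, that the equations for $N$ Brownian particles with short range interaction converge uniformly to the viscosity solution. This includes the scaling in which a particle has, on average, boundedly many neighbors.
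\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study Hamilton--Jacobi equations on the space of probability measures whose coefficients see the density of the measure at each point:
\begin{equation}\label{eq:HJ}
\left\{
\begin{aligned}
&-\del_tU(t,\mu)-\int_\Td\Phi(\mu(x))\dv_x\del_\mu U(t,\mu,x)\,dx\\
&\qquad+\int_\Td H\bigl(x,\mu(x),\del_\mu U(t,\mu,x)\bigr)dx=\cF(\mu)&&\text{in }[0,T)\times\cK,\\
&U(T,\mu)=\cG(\mu)&&\text{in }\cK.
\end{aligned}
\right.
\end{equation}
Here $\del_\mu U$ is the Wasserstein gradient, $\Phi$ is increasing, and $\cK$ is either $\cP(\Td)$ or the set of probability densities bounded by a given constant. The choice $\Phi(\rho)=\rho$, $H(x,\rho,p)=\rho\,h(x,p)$ gives a semilinear equation of the kind treated by Daudin and Seeger \cite{DS}. When $\Phi$ or $H$ is nonlinear in $\rho$, the Hamiltonian in \eqref{eq:HJ} is discontinuous in $\mu$ for every Wasserstein distance, and is only defined at absolutely continuous measures.

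If $H$ is convex in $p$ and $\cL(x,\rho,j):=\sup_p\{-j\cdot p-H(x,\rho,p)\}$, the natural candidate for a solution is
\begin{equation}\label{eq:value}
W(t_0,\mu_0):=\inf_{(\mu,j)}\left\{\int_{t_0}^T\Bigl(\int_\Td\cL(x,\mu_t(x),j_t(x))\,dx+\cF(\mu_t)\Bigr)dt+\cG(\mu_T)\right\},
\end{equation}
where
\begin{equation}\label{eq:dyn}
\del_t\mu+\dv j=\Delta\Phi(\mu)\quad\text{in }(t_0,T)\times\Td,\qquad\mu_{t_0}=\mu_0.
\end{equation}
This is mean field control with congestion \cite{AL}. For $H=\sigma(\rho)|p|^2$, the running cost is also the large deviation rate of a lattice gas with diffusivity $\Phi'$ and mobility $\sigma$ \cite{KOV}. Equation \eqref{eq:HJ} is then the time dependent Hamilton--Jacobi equation of macroscopic fluctuation theory \cite{MFT}. Zero-sum games lead to nonconvex $H$.

We show that \eqref{eq:HJ} satisfies a comparison principle for bounded, possibly discontinuous sub- and supersolutions, and that it has a unique continuous solution. For linear diffusion, Lipschitz continuity in the $1$-Wasserstein distance propagates from the terminal datum. For smooth convex $H$, the solution is \eqref{eq:value}. Finally, we solve the convergence problem for the $N$-particle equations
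\begin{equation}\label{eq:N}
-\del_tV^N-\sum_{i=1}^N\Delta_{x_i}V^N+\frac1N\sum_{i=1}^Nh\bigl(x_i,\rho_i(\bx),N\nabla_{x_i}V^N\bigr)=\cF(m_\bx),\qquad V^N(T,\bx)=\cG(m_\bx),
\end{equation}
on $[0,T]\times(\Td)^N$, where
\[
m_\bx:=\frac1N\sum_{i=1}^N\delta_{x_i},\qquad\rho_i(\bx):=\frac1{N\epsilon_N^d}\sum_{j=1}^NK\Bigl(\frac{x_i-x_j}{\epsilon_N}\Bigr).
\]
The range $\epsilon_N\to0$ may be as small as the interparticle distance $N^{-1/d}$. At that scale the limiting Hamiltonian is an average of $h$ over a Poisson cloud of neighbors.

The central step is to find a penalization for the doubling of variables. The difference of the Hamiltonians at $\mu$ and $\nu$ is bounded by an expression that is convex in the gradient, even when $H$ is not. We regard this expression as the Hamiltonian of a control problem for finitely many Fourier modes of $\mu-\nu$, and we take a mollification of its value function as the penalization. To show that this function is small near the diagonal, we test each controlled trajectory against the solution of
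\begin{equation}\label{eq:dual}
\del_t\phi+a(t,x)\Delta\phi+\beta(t,x)\bigl(1+|\nabla\phi|^2\bigr)=0,
\end{equation}
with bounded measurable coefficients chosen according to the trajectory. The continuity of $U$ in the measure variable then comes from the Krylov--Safonov estimate for \eqref{eq:dual}.

There are now many comparison principles for equations with idiosyncratic noise whose Hamiltonian is continuous in the measure for a weak metric. They use finite dimensional approximation \cite{CGKPR}, negative Sobolev norms \cite{SY,DJS,BEHZ}, or the $2$-Wasserstein distance with an entropy penalization \cite{DS}; see also \cite{BL} for unbounded solutions. Convergence of the particle equations is proved in that setting for nonconvex Hamiltonians in \cite{DJS}, and optimal rates for mean field control are obtained in \cite{DDJ,Munoz}. These results do not allow the coefficients of the gradient to depend on $\mu(x)$. For monotone mean field games with a local cost, Cardaliaguet \cite{Card} proves convergence when the range of the interaction shrinks slowly. The regime $N\epsilon_N^d\to\infty$ is that of moderate interactions \cite{Oel}.

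A second line of work is the approach of Feng and Kurtz \cite{FK} to large deviations. Comparison is known for controlled gradient flows in Hilbert and Wasserstein spaces \cite{FK,FKat}, which correspond to constant or linear mobility, and more generally under an evolutionary variational inequality \cite{CKT}. A one dimensional hydrodynamic model is treated in \cite{FMZ}. To our knowledge, no comparison principle was available in general dimension for the mobility $\rho(1-\rho)$ of the exclusion process, or for nonconvex Hamiltonians depending locally on the density. On the side of trajectories, the closest results concern the approximation and uniqueness of solutions of \eqref{eq:dyn} with finite quadratic cost \cite{QRV,FG}. We do not use them.

Several ingredients are borrowed. The entropy penalization comes from \cite{FK,DS}, and our definition of solution is modelled on that of \cite{DS}. Smoothing the value function of a perturbed control problem is a classical device in control duality and converse Lyapunov theory \cite{Vinter,CLS}. Testing against \eqref{eq:dual} is a nonlinear version of the duality method for filtration equations \cite{Vaz}. Existence follows Ishii's form of Perron's method \cite{Ishii}, and the local equilibrium argument follows the entropy method of \cite{GPV}.

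The results have the following limits. We work on the torus, nonlinear diffusion requires bounded densities, and nonlocal dependence enters only through $\cF$ and $\cG$. In particular, the theorems of \cite{DS} are not special cases of ours. We obtain no rate of convergence.

Section \ref{sec:main} contains the definitions and statements. The penalization is constructed in Section \ref{sec:pen} and used in Section \ref{sec:uniq} to prove comparison. Section \ref{sec:exist} treats existence and the control formula, and Section \ref{sec:conv} the limit $N\to\infty$.

\subsection*{Notation}
We write $\Td=\R^d/\mathbb Z^d$, and equip $\cP(\Td)$ with the $1$-Wasserstein distance $d_1$. An absolutely continuous measure is identified with its density. The norm of $L^q(\Td)$ is $\|\cdot\|_q$, the inner product of $L^2(\Td)$ is $\langle\cdot,\cdot\rangle$, and $P_t=e^{t\Delta}$ is the heat semigroup. Integrals without a domain are over the torus. The constant $C$ may change from line to line.

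\section{Notion of solution and main results}\label{sec:main}

\subsection{Assumptions and preliminary facts}
Fix $R\in(1,\infty]$ and set
\[
\cK:=\{\mu\in\cP(\Td):\mu\le R\,dx\},\qquad\chi(\rho):=\rho(1-\rho/R).
\]
For $R=\infty$ this means $\cK=\cP(\Td)$ and $\chi(\rho)=\rho$. The set $\cK$ is compact and convex. We assume throughout that there are $\kappa\in(0,1]$ and $L\ge1$ such that, for all real $0\le\rho'\le\rho\le R$,
\begin{equation}\label{A:Phi}
\kappa(\rho-\rho')\le\Phi(\rho)-\Phi(\rho')\le\kappa^{-1}(\rho-\rho'),\qquad\text{and }\Phi(\rho)=\rho\text{ if }R=\infty.
\end{equation}
The function $H$ is Borel and satisfies, for all $x,p,q$,
\begin{equation}\label{A:H}
\left\{
\begin{aligned}
&|H(x,0,0)|\le L,\\
&|H(x,\rho,p)-H(x,\rho',p)|\le L(1+|p|^2)|\rho-\rho'|,\\
&|H(x,\rho,p)-H(x,\rho,q)|\le L\chi(\rho)(1+|p|+|q|)|p-q|.
\end{aligned}
\right.
\end{equation}
The factor $\chi$ says that no current can be driven through an empty or saturated region. Finally,
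\begin{equation}\label{A:FG}
\cG\in C(\cK),\qquad\cF\text{ is Lipschitz for }d_1.
\end{equation}
Enlarging $L$, we have $|\cF(\mu)-\cF(\nu)|\le L\|\mu-\nu\|_1$.

Let $\mathsf s''=1/\chi$ with $\mathsf s(1)=\mathsf s'(1)=0$. The entropy is $\cE(\mu):=\int\mathsf s(\mu(x))dx$ if $\mu$ has a density, and $+\infty$ otherwise. It is nonnegative, convex and lower semicontinuous. It is the Boltzmann entropy if $R=\infty$, and it is bounded on $\cK$ if $R<\infty$. We put
\[
\cD:=[0,T]\times\{\mu\in\cK:\cE(\mu)<\infty\}.
\]
This set is dense in $[0,T]\times\cK$, since $P_\tau\mu$ is smooth with values in $(0,R)$ for $\tau>0$. The Fisher information
\begin{equation}\label{eq:Fisher}
\cI(\mu):=\sup_{\xi\in C^\infty(\Td;\R^d)}\int\bigl(-2\dv\xi-|\xi|^2\bigr)d\mu
\end{equation}
is lower semicontinuous. If it is finite, then $\mu\in W^{1,1}$ and $\cI(\mu)=\int|\nabla\mu|^2/\mu$, so that
\begin{equation}\label{eq:Fisher2}
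\|\nabla\mu\|_1^2\le\cI(\mu),\qquad\text{and}\qquad\|\nabla\mu\|_2^2\le R\,\cI(\mu)\ \text{ if }R<\infty.
\end{equation}

A \emph{test function} is a function $\Psi(t,\mu)=\psi(t,P_1\mu)$ with $\psi\in C^2([0,T]\times L^2(\Td))$. Its Wasserstein gradient $\del_\mu\Psi(t,\mu)=\nabla P_1D\psi(t,P_1\mu)$ is a smooth vector field, which depends continuously on $(t,\mu)$ in $C^1$. Smooth functions of $t$ and of finitely many Fourier coefficients of $\mu$ are test functions, so test functions are dense in $C([0,T]\times\cK)$. An extremum at $(t_0,\mu_0)$ can be made strict with the help of $|t-t_0|^2+\|P_1\mu-P_1\mu_0\|_2^2$, without changing first derivatives there.

For a density $\mu\in\cK$, a field $p\in C^1(\Td;\R^d)$ and $\delta,A>0$, define
\begin{align*}
\cH(\mu,p)&:=\int\bigl[-\Phi(\mu)\dv p+H(x,\mu,p)\bigr]dx-\cF(\mu),\\
\cR_A(\mu,p)&:=A\int(1+|p|^2)d\mu-A^{-1}\cI(\mu),\qquad\cH^\pm_{\delta,A}:=\cH\pm\delta\cR_A.
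\end{align*}
For every $\mu\in\cK$ with $\cI(\mu)=\infty$ we set $\cH^-_{\delta,A}=+\infty$ and $\cH^+_{\delta,A}=-\infty$. Note that $\cR_A$ increases with $A$.

\begin{lem}\label{L:lsc}
On $\cK\times C^1(\Td;\R^d)$, the function $\cH^-_{\delta,A}$ is lower semicontinuous and $\cH^+_{\delta,A}$ is upper semicontinuous.
\end{lem}

\begin{proof}
By \eqref{A:H}, $|H(x,\rho,p)|\le L+L\rho(1+|p|^2)$. Hence $\cH(\mu,p)$ is bounded when $p$ is bounded in $C^1$. Let $(\mu_n,p_n)\to(\mu,p)$ with $\cH^-_{\delta,A}(\mu_n,p_n)$ bounded above. Then $\cI(\mu_n)$ is bounded, and $\mu_n\to\mu$ in $L^1$ by \eqref{eq:Fisher2}. Therefore $\cH(\mu_n,p_n)\to\cH(\mu,p)$, and the first claim follows from the lower semicontinuity of $\cI$. The second is proved in the same way.
\end{proof}

Set $A_0:=(2+5L^2)/\kappa$ and $\delta_0:=\kappa/(4L)$.

\begin{lem}\label{L:entropy}
\begin{enumerate}[(a)]
\item Let $\Psi$ be a test function, $\delta>0$, and let $\mu$ maximize $\Psi(t,\cdot)-\delta\cE$ over $\cK$. Then $\mu$ is smooth with values in $(0,R)$, and $\del_\mu\Psi(t,\mu)=\delta\nabla\mathsf s'(\mu)$.
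\item Let $\mu\in\cK$ be smooth with values in $(0,R)$, let $\zeta=\nabla\mathsf s'(\mu)$, and let $0<\delta\le\delta_0$. Then, for all $p$,
\[
\cH^-_{\delta,A_0}(\mu,p)\le\cH(\mu,p+\delta\zeta),\qquad\cH(\mu,p-\delta\zeta)\le\cH^+_{\delta,A_0}(\mu,p).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $f=P_1D\psi(t,P_1\mu)$. Compare $\mu$ with $\mu+\theta(\nu-\mu)$, use the convexity of $\cE$, and let $\theta\to0$. This shows that $\mu$ maximizes $\nu\mapsto\int f\,d\nu-\delta\cE(\nu)$. Since $\mathsf s'$ is an increasing diffeomorphism of $(0,R)$ onto $\R$, the unique maximizer is $(\mathsf s')^{-1}(f/\delta+c)$, where $c$ normalizes the mass.

(b) We have $\nabla\mu=\chi(\mu)\zeta$. Integration by parts, \eqref{A:H} and Young's inequality give
\begin{equation}\label{eq:absorb}
\begin{aligned}
\pm\frac{\cH(\mu,p\pm\delta\zeta)-\cH(\mu,p)}\delta
&\ge\int\chi(\mu)\Bigl[\kappa|\zeta|^2-L(1+2|p|+\delta|\zeta|)|\zeta|\Bigr]dx\\
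&\ge\int\chi(\mu)\Bigl[\frac\kappa2|\zeta|^2-\frac{5L^2}\kappa(1+|p|^2)\Bigr]dx\ge-\cR_{A_0}(\mu,p).
\end{aligned}
\end{equation}
The last step uses $\chi(\mu)\le\mu$.
\end{proof}

\subsection{Viscosity solutions and main results}

\begin{defn}\label{D:delta}
An upper semicontinuous $u:[0,T]\times\cK\to[-\infty,\infty)$ is a \emph{$(\delta,A)$-subsolution} if, whenever $\Psi$ is a test function and $u-\Psi$ has a finite global maximum at $(t,\mu)$ with $t<T$,
\[
-\del_t\Psi(t,\mu)+\cH^-_{\delta,A}\bigl(\mu,\del_\mu\Psi(t,\mu)\bigr)\le0.
\]
A lower semicontinuous $v:[0,T]\times\cK\to(-\infty,\infty]$ is a \emph{$(\delta,A)$-supersolution} if, at every finite global minimum of $v-\Psi$ with $t<T$,
\[
-\del_t\Psi(t,\mu)+\cH^+_{\delta,A}\bigl(\mu,\del_\mu\Psi(t,\mu)\bigr)\ge0.
\]
Each inequality includes the assertion that $\cI(\mu)<\infty$.
\end{defn}

For a function $f$ on $\cD$, we denote by $f^*$ and $f_*$ its upper and lower semicontinuous envelopes on $[0,T]\times\cK$.

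\begin{defn}\label{D:sol}
A bounded $U:\cD\to\R$ is a \emph{viscosity subsolution} of \eqref{eq:HJ} if, for some $A$ and all small $\delta>0$, $(U-\delta\cE)^*$ is a $(\delta,A)$-subsolution. It is a \emph{viscosity supersolution} if, for some $A$ and all small $\delta>0$, $(U+\delta\cE)_*$ is a $(\delta,A)$-supersolution. It is a \emph{viscosity solution} if it is both and $U^*(T,\cdot)=U_*(T,\cdot)=\cG$.
\end{defn}

\begin{rmk}\label{R:consistent}
By Lemma \ref{L:entropy}, a test function that is a classical sub- or supersolution at smooth densities is a viscosity sub- or supersolution, with $A=A_0$ and for all $\delta\le\delta_0$. As in \cite{DS}, the gradient of the entropy is traded for an error of order $\delta$. In contrast with \cite{DS}, we use only smooth test functions, we allow the error to be quadratic in the gradient, and we retain part of the Fisher information. The retained part is what makes Lemma \ref{L:lsc} true.
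\end{rmk}

\begin{thm}\label{T:comparison}
Let $U$ be a viscosity subsolution and $V$ a viscosity supersolution of \eqref{eq:HJ}. Then
\[
U-V\le\max_\cK\bigl\{U^*(T,\cdot)-V_*(T,\cdot)\bigr\}\quad\text{in }\cD.
\]
\end{thm}

\begin{thm}\label{T:existence}
Equation \eqref{eq:HJ} has a unique viscosity solution $U$, and $U$ extends continuously to $[0,T]\times\cK$. If $\cG$ is $M$-Lipschitz for $d_1$, then
\[
|U(t,\mu)-U(t,\nu)|\le C\,d_1(\mu,\nu)^\alpha,
\]
where $C$ and $\alpha\in(0,1]$ depend only on $M,d,T,\kappa,L,R$. If $\Phi(\rho)=\rho$, one can take $\alpha=1$.
\end{thm}

In \eqref{eq:value}, the infimum is taken over $\mu\in C([t_0,T];\cK)$ with $\int_{t_0}^T\cI(\mu_t)dt<\infty$ and $j\in L^1((t_0,T)\times\Td;\R^d)$ satisfying \eqref{eq:dyn} in the sense of distributions.

\begin{thm}\label{T:control}
If $\Phi$ and $H$ are smooth and $H$ is convex in $p$, then $U=W$ in $\cD$.
\end{thm}

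We turn to \eqref{eq:N}, with $R=\infty$. Assume that $h:\Td\times[0,\infty)\times\R^d\to\R$ is locally Lipschitz and
\begin{equation}\label{A:h}
|h|+(1+\rho)|\del_\rho h|\le L(1+|p|^2),\qquad|\nabla_ph|\le L(1+|p|).
\end{equation}
Assume also that $K\ge0$ is Lipschitz on $\R^d$ and supported in the unit ball, with $\int_{\R^d} K=1$ and $K(0)>0$, and that
\begin{equation}\label{A:range}
\epsilon_N\to0,\qquad N\epsilon_N^d\to\gamma\in(0,\infty].
\end{equation}
By the theory of semilinear parabolic equations with quadratic growth \cite[Chapter V]{LSU}, \eqref{eq:N} has a unique solution that is classical for $t<T$ and continuous up to $t=T$. Let $\Pi_\rho$ be a Poisson point process on $\R^d$ with intensity $\gamma\rho$, and define
\begin{equation}\label{eq:Heff}
H(x,\rho,p):=\rho\,\E\,h(x,Z_\rho,p),\qquad
Z_\rho:=\begin{cases}\rho&\text{if }\gamma=\infty,\\ \gamma^{-1}\Bigl(K(0)+\sum_{y\in\Pi_\rho}K(y)\Bigr)&\text{if }\gamma<\infty.\end{cases}
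\end{equation}

\begin{thm}\label{T:conv}
Assume \eqref{A:FG}, \eqref{A:h} and \eqref{A:range}. Then \eqref{eq:Heff} satisfies \eqref{A:H} for some constant, and the viscosity solution $U$ of \eqref{eq:HJ} with this Hamiltonian satisfies
\[
\lim_{N\to\infty}\ \sup_{[0,T]\times(\Td)^N}\bigl|V^N(t,\bx)-U(t,m_\bx)\bigr|=0.
\]
\end{thm}

\subsection{Motivation for the choice of penalization}
Take $\Phi(\rho)=\rho$ and $H=\chi(\rho)|p|^2$ with $R<\infty$, and double the variables with $\frac1{2\epsilon}\|\mu-\nu\|_{\dot H^{-1}}^2$. The common gradient is $\nabla\phi$, where $-\epsilon\Delta\phi=\mu-\nu$. The diffusion provides the good term $\epsilon\|\Delta\phi\|_2^2$, while the two Hamiltonians differ by as much as $\epsilon\int|\Delta\phi||\nabla\phi|^2$. The inequality
\begin{equation}\label{eq:GN}
\|\nabla\phi\|_4^2\le C\|\phi\|_\infty\|\Delta\phi\|_2
\end{equation}
allows us to absorb this error when $\phi$ is small, but no such smallness is available. The distance $d_2$ raises a different problem: the densities at two matched points differ by the Jacobian of the transport map.

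What is needed is a penalization whose derivative stays in a class of functions that is stable under \eqref{eq:dual}, whatever the coefficients. Such a class is equicontinuous, and equicontinuity can replace smallness in \eqref{eq:GN}. The construction of Section \ref{sec:pen} exploits this without describing the class.

\subsection{Examples}
For the simple exclusion process with mean occupation $1/R$, let $\mu$ be $R$ times the occupation density. Up to a scaling of $U$, the equation of macroscopic fluctuation theory is \eqref{eq:HJ} with $\Phi(\rho)=\rho$ and $H=\chi(\rho)|p|^2$. More generally, for $R<\infty$ one may take any scalar diffusivity between two positive constants, any Lipschitz mobility $0\le\sigma\le C\chi$, and any bounded measurable external field.

With $R=\infty$, Theorem \ref{T:conv} applies to the congestion model
\[
h(x,\rho,p)=\frac{|p|^2}{2(1+\rho)^q}-f(\rho),\qquad q\ge0,
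\]
if $f$ and $(1+\rho)f'$ are bounded. It applies equally to the noncoercive Isaacs Hamiltonian $h=(p_1^2-p_2^2)/(1+\rho)$.

\section{Construction of the penalization}\label{sec:pen}

Let $E_n$ be the space of real trigonometric polynomials of degree at most $n$ in each variable, with the $L^2$ norm. Let $J=J_n$ be the convolution with the Fej\'er kernel $F_n\in E_n$, which is even, nonnegative and of integral one. With $\theta_n:=\int|y|F_n(y)dy\to0$,
\begin{equation}\label{eq:Fejer}
\|Jf-f\|_q\le\theta_n\|\nabla f\|_q,\qquad d_1(J\mu,\mu)\le\theta_n.
\end{equation}
In this section, $C$ and $\alpha$ depend only on $M,d,T,\kappa,L,R$.

\begin{prop}\label{P:pen}
Let $M>0$. There are $C>0$ and $\alpha\in(0,1]$, with $\alpha=1$ if $\Phi(\rho)=\rho$, such that the following holds. For all $\delta,A,\eta>0$ there are $n$ and $\psi\in C^\infty([0,T]\times E_n)$ such that $\Psi(t,\mu,\nu):=\psi(t,J(\mu-\nu))$ satisfies, on $[0,T]\times\cK^2$,
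\begin{enumerate}[(a)]
\item $\Psi(T,\mu,\nu)\ge Md_1(\mu,\nu)-\eta$;
\item $\Psi(t,\mu,\nu)\le C\bigl(d_1(\mu,\nu)^\alpha+A\delta\bigr)+\eta$;
\item $\del_t\Psi+\cH^+_{\delta,A}(\nu,p)-\cH^-_{\delta,A}(\mu,p)<0$, where $p=\del_\mu\Psi=-\del_\nu\Psi$.
\end{enumerate}
\end{prop}

We first collect estimates for \eqref{eq:dual}. They are classical in nature, and we include the proof to make the dependence of the constants clear. We use the growth lemma of Krylov and Safonov \cite{KS}, in the following form. Let $Q_r=[t,t+r^2]\times B_r(x)$ and $\kappa\le a\le\kappa^{-1}$. If $w\ge0$ is smooth, $\del_tw+a\Delta w\le B$ in $Q_r$ with $B\ge0$, and $w\ge m$ on half of $Q_r$, then $w\ge c(d,\kappa)m-Br^2$ on $Q_{r/2}$.

\begin{lem}\label{L:dual}
Let $a,\beta$ be measurable on $[-1,T]\times\Td$ with $\kappa\le a\le\kappa^{-1}$ and $|\beta|\le2L$. Let $\Lip f\le M$ and $\int f=0$. Then there is $\phi\in H^1(-1,T;L^2)\cap L^2(-1,T;H^2)$ that solves \eqref{eq:dual} almost everywhere, with $\phi(T)=f$ and
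\begin{equation}\label{eq:dualbounds}
\sup_t\|\phi(t)\|_{C^{0,\alpha}}+\int_{-1}^T\bigl(\|\del_t\phi\|_2^2+\|\Delta\phi\|_2^2+\|\nabla\phi\|_4^4\bigr)dt\le C.
\end{equation}
If $a\equiv1$, this holds with $\alpha=1$.
\end{lem}

\begin{proof}
Suppose first that $a,\beta,f$ are smooth. A smooth solution exists by \cite[Chapter V]{LSU}, and $|\phi|\le C$ by the maximum principle.

\emph{Step 1: H\"older bound.} Let $\lambda=2L/\kappa$, and let $w$ be either $\phi-\inf_{Q_r}\phi$ or $\sup_{Q_r}\phi-\phi$. The function $\tilde w=1-e^{-\lambda w}$ satisfies $\del_t\tilde w+a\Delta\tilde w\le2L\lambda$ in $Q_r$. It is comparable to $w$, because $\phi$ is bounded. For one of the two choices, $w\ge\frac12\osc_{Q_r}\phi$ on half of $Q_r$. The growth lemma gives
\[
\osc_{Q_{r/2}}\phi\le(1-C^{-1})\osc_{Q_r}\phi+Cr^2.
\]
By iteration, $\osc_{Q_{r'}}\phi\le C(r'/r)^{\alpha'}$ for $r'\le r\le1$ and some $\alpha'\in(0,1)$, provided $Q_r$ lies in the domain.

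For $0<\epsilon\le1$, the functions $P_{\epsilon^2}f\pm C(\epsilon+(T-t)/\epsilon)$ are barriers. Hence $|\phi(t)-f|\le C\sqrt{T-t}$. To estimate $|\phi(t,x)-\phi(t,y)|$ for small $|x-y|$, use this bound if $T-t\le|x-y|$, and otherwise use the oscillation bound with $r=|x-y|^{1/2}$. This gives the H\"older bound with $\alpha=\alpha'/2$.

\emph{Step 2: Integral bounds.} Apply \eqref{eq:GN} to $\phi-P_{\epsilon^2}\phi$. By Step 1,
\[
\|\nabla\phi\|_4^2\le C\epsilon^\alpha\|\Delta\phi\|_2+C\epsilon^{-2}.
\]
Multiplying \eqref{eq:dual} by $\Delta\phi$ and integrating, we get
\[
\kappa\int_{-1}^T\|\Delta\phi\|_2^2dt\le\frac12\|\nabla f\|_2^2+2L\int_{-1}^T\bigl(1+\|\nabla\phi\|_4^2\bigr)\|\Delta\phi\|_2dt.
\]
A fixed small $\epsilon$ bounds $\Delta\phi$ in $L^2$, and hence $\nabla\phi$ in $L^4$. The equation then bounds $\del_t\phi$ in $L^2$.

\emph{Step 3: The case $a\equiv1$.} Let $G=\sup|\nabla\phi|$, and suppose $G\ge1$. Duhamel's formula on $[t,\min(t+\tau,T)]$ and Step 1 give, for every $\tau>0$,
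\[
G\le M+C\tau^{(\alpha-1)/2}+C\sqrt\tau\,G^2.
\]
The choice $\sqrt\tau=(2CG)^{-1}$ yields $G\le2M+C'G^{1-\alpha}$, so $G$ is bounded.

\emph{Step 4: General data.} Mollify $a,\beta,f$. Along a subsequence, the solutions converge weakly in $H^1(L^2)\cap L^2(H^2)$, and their gradients converge strongly in $L^2$. The coefficients converge almost everywhere and boundedly. The equation and the bounds therefore pass to the limit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:pen}]
\emph{Step 1: A convex majorant.} A \emph{control} is a triple $c=(\mu,\nu,\xi)$, where $\mu,\nu\in\cK$ have finite Fisher information and $\xi$ is a smooth vector field. We attach to it
\[
r=\mu-\nu,\qquad w=\Phi(\mu)-\Phi(\nu),\qquad\omega=2L|r|+A\delta(\mu+\nu),\qquad I=\cI(\mu)+\cI(\nu).
\]
Its position, velocity and cost are
\[
z(c):=Jr,\qquad b(c):=J\bigl[\Delta w-2\dv(\omega\xi)\bigr],\qquad\ell(c):=\int\omega\bigl(|\xi|^2-1\bigr)dx+\frac\delta AI.
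\]
Both $z(c)$ and $b(c)$ lie in $E_n$. For any smooth $\psi$, the gradient in (c) is $p=\nabla JD\psi(t,Jr)$. By \eqref{A:H} and \eqref{A:FG},
\begin{align*}
\cH^+_{\delta,A}(\nu,p)-\cH^-_{\delta,A}(\mu,p)&\le\int w\dv p\,dx+\int\omega(1+|p|^2)dx-\frac\delta AI\\
&=\langle b(c),D\psi(t,z(c))\rangle-\ell(c),\qquad\text{for }c=(\mu,\nu,p).
\end{align*}
Property (c) is trivial if $I=\infty$. It therefore follows from
\begin{equation}\label{eq:goal}
\del_t\psi(t,z(c))+\langle b(c),D\psi(t,z(c))\rangle<\ell(c)\quad\text{for all $t$ and all controls }c.
\end{equation}

\emph{Step 2: The auxiliary control problem.} For $z\in E_n$ let
\[
g(z):=\max\Bigl\{\langle z,f\rangle:\Lip f\le M,\ \int f=0\Bigr\}.
\]
Fix $k>0$. For $(t,z)\in[-1,T]\times E_n$, define
\[
\psi_0(t,z):=\sup\left\{g(z_T)-\int_t^T\Bigl(\ell(c_s)+k\|z_s-z(c_s)\|_2^2\Bigr)ds\right\},\qquad z_s:=z+\int_t^sb(c_\tau)d\tau.
\]
The supremum is over families of controls $(c_s)_{-1\le s\le T}$ that are constant on the intervals of a finite partition. As a supremum of continuous functions, $\psi_0$ is lower semicontinuous. The control $(1,1,0)$ has zero position, zero velocity and negative cost, so
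\begin{equation}\label{eq:lower}
\psi_0(t,z)\ge g(z)-k(T-t)\|z\|_2^2.
\end{equation}
We claim that
\begin{equation}\label{eq:upper}
\psi_0(t,z)\le C\sup_{\|f\|_{C^{0,\alpha}}\le1}\langle z,f\rangle+C\Bigl(A\delta+\frac{A\theta_n^2}\delta+\frac1k\Bigr).
\end{equation}

\emph{Step 3: Proof of \eqref{eq:upper}.} Fix a family $(c_s)$, and let $f$ attain the maximum in $g(z_T)$. By \eqref{A:Phi}, $w=ar$ for a measurable function $a(s,x)\in[\kappa,\kappa^{-1}]$. We take $a\equiv1$ if $\Phi(\rho)=\rho$. Let $\beta:=2L\operatorname{sign}(Jr)$, and let $\phi$ be given by Lemma \ref{L:dual}. For almost every $s$,
\[
\frac d{ds}\langle z_s,\phi\rangle=\langle Jw,\Delta\phi\rangle+2\int\omega\,\xi\cdot J\nabla\phi\,dx+\langle Jr,\del_s\phi\rangle+\langle z_s-Jr,\del_s\phi\rangle.
\]
The inequalities of Young and Jensen give
\[
2\int\omega\,\xi\cdot J\nabla\phi\,dx\le\int\omega|\xi|^2dx+\int(J\omega)|\nabla\phi|^2dx=\ell(c_s)-\frac\delta AI+\int(J\omega)(1+|\nabla\phi|^2)dx.
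\]
Using \eqref{eq:dual} in the third term and Young's inequality in the fourth, we obtain
\begin{equation}\label{eq:along}
\frac d{ds}\langle z_s,\phi\rangle-\ell(c_s)-k\|z_s-Jr\|_2^2\le X-\frac\delta AI+\frac1{4k}\|\del_s\phi\|_2^2,
\end{equation}
where
\[
X:=\langle Jw-aJr,\Delta\phi\rangle+\int\Bigl[2L\bigl(J|r|-|Jr|\bigr)+A\delta J(\mu+\nu)\Bigr](1+|\nabla\phi|^2)dx.
\]
By \eqref{eq:Fejer}, applied to $r$ and to $|r|$, we have $\bigl\|J|r|-|Jr|\bigr\|_q\le2\theta_n\|\nabla r\|_q$.

If $\Phi(\rho)=\rho$, the first term of $X$ vanishes and $\nabla\phi$ is bounded. Taking $q=1$ and using \eqref{eq:Fisher2}, we get $X\le C(\theta_n\sqrt I+A\delta)$. Otherwise $R<\infty$. We then take $q=2$, and note that $J(\mu+\nu)\le2R$ and
\[
\|Jw-aJr\|_2\le\|Jw-w\|_2+\kappa^{-1}\|r-Jr\|_2\le C\theta_n\sqrt I.
\]
In both cases,
\[
X\le C\bigl(\theta_n\sqrt I+A\delta\bigr)B,\qquad B:=1+\|\Delta\phi\|_2+\|\nabla\phi\|_4^2.
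\]
It follows that $X-\delta I/A\le CA\theta_n^2B^2/\delta+CA\delta B$. By \eqref{eq:dualbounds}, $\int B^2ds\le C$. Integrating \eqref{eq:along} over $[t,T]$ and using $\langle z_T,\phi(T)\rangle=g(z_T)$ proves \eqref{eq:upper}.

\emph{Step 4: Mollification.} By \eqref{eq:lower} and \eqref{eq:upper}, $\psi_0$ is locally bounded. Using a fixed control $c$ on $[t,t+\tau]$ shows that
\begin{equation}\label{eq:DPP}
\psi_0(t+\tau,z+\tau b(c))-\psi_0(t,z)\le\tau\ell(c)+k\int_0^\tau\|z+sb(c)-z(c)\|_2^2ds.
\end{equation}
Let $\varrho$ be a smooth probability density on $\R\times E_n$ with compact support in $\{0<s<\epsilon,\ \|y\|_2<\epsilon\}$, where $\epsilon<1$. Set
\[
\psi(t,z):=\iint\psi_0(t-s,z-y)\varrho(s,y)\,ds\,dy+2k\epsilon^2(T-t).
\]
Write \eqref{eq:DPP} at $(t-s,z(c)-y)$, average against $\varrho$, divide by $\tau$ and let $\tau\to0$. The left side of \eqref{eq:goal} is then seen to be at most $\ell(c)-k\epsilon^2$. This proves (c).

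By \eqref{eq:Fejer} and Kantorovich duality, $g(J(\mu-\nu))\ge M(d_1(\mu,\nu)-2\theta_n)$. Also $\langle J(\mu-\nu),f\rangle\le d_1(\mu,\nu)^\alpha$ if $\|f\|_{C^{0,\alpha}}\le1$, by H\"older's inequality along an optimal coupling. Thus (a) and (b) follow from \eqref{eq:lower} and \eqref{eq:upper}, if we first take $n$ and $k$ large and then $\epsilon$ small.
\end{proof}

\section{Uniqueness and stability}\label{sec:uniq}

\subsection{Proof of the comparison principle}

\begin{prop}\label{P:core}
Let $u$ be a $(\delta,A)$-subsolution and $v$ a $(\delta,A)$-supersolution. Assume that
\[
u(T,\mu)-v(T,\nu)\le\epsilon+Md_1(\mu,\nu)\quad\text{on }\cK^2.
\]
Then, with $C$ and $\alpha$ as in Proposition \ref{P:pen},
\[
u(t,\mu)-v(t,\nu)\le\epsilon+C\bigl(d_1(\mu,\nu)^\alpha+A\delta\bigr)\quad\text{on }[0,T]\times\cK^2.
\]
\end{prop}

\begin{proof}
Fix $\eta>0$ and take $\Psi$ from Proposition \ref{P:pen}. We may assume that
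\[
m:=\sup_{t,\mu,\nu}\{u(t,\mu)-v(t,\nu)-\Psi(t,\mu,\nu)\}>-\infty.
\]
For $\tau>0$, the upper semicontinuous function
\[
u(t,\mu)-v(s,\nu)-\Psi(t,\mu,\nu)-\frac{|t-s|^2}{2\tau}
\]
attains a finite maximum, not smaller than $m$, at some $(\bar t,\bar s,\bar\mu,\bar\nu)$. If $\bar t,\bar s<T$, Definition \ref{D:delta} gives, with $p=\del_\mu\Psi(\bar t,\bar\mu,\bar\nu)$,
\[
-\del_t\Psi-\frac{\bar t-\bar s}\tau+\cH^-_{\delta,A}(\bar\mu,p)\le0\le-\frac{\bar t-\bar s}\tau+\cH^+_{\delta,A}(\bar\nu,p).
\]
This contradicts property (c). So $\bar t=T$ or $\bar s=T$.

Since $u$ and $-v$ are bounded above, $|\bar t-\bar s|\to0$ as $\tau\to0$. Compactness, semicontinuity and property (a) then give $m\le\epsilon+\eta$. The result follows from property (b), because $\eta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:comparison}]
Adding a constant to $V$, we may assume that the maximum at time $T$ is zero. By compactness and semicontinuity, for each $\epsilon>0$ there is $M$ such that
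\[
U^*(T,\mu)-V_*(T,\nu)\le\epsilon+Md_1(\mu,\nu).
\]
Since $\cE\ge0$, Proposition \ref{P:core} applies, with the larger of the two constants $A$. For small $\delta$ it gives
\begin{equation}\label{eq:modulus}
(U-\delta\cE)^*(t,\mu)-(V+\delta\cE)_*(t,\nu)\le\epsilon+C\bigl(d_1(\mu,\nu)^\alpha+A\delta\bigr),
\end{equation}
where $C$ and $\alpha$ depend on $M$ but not on $\delta$. Take $\mu=\nu$ of finite entropy, and let $\delta\to0$ and then $\epsilon\to0$.
\end{proof}

\subsection{Regularity and stability}

\begin{cor}\label{C:reg}
Every viscosity solution $U$ extends continuously to $[0,T]\times\cK$, and satisfies the estimate of Theorem \ref{T:existence} if $\cG$ is Lipschitz.
\end{cor}

\begin{proof}
Take $V=U$ in \eqref{eq:modulus} and let $\delta\to0$. This shows that the functions $U(t,\cdot)$ are uniformly equicontinuous on $\{\cE<\infty\}$. If $\cG$ is $M$-Lipschitz we may take $\epsilon=0$, which gives the stated estimate. For $\mu=\nu$ of finite entropy, \eqref{eq:modulus} also gives
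\[
\limsup_{s\to t}U(s,\mu)-\liminf_{s\to t}U(s,\mu)\le2\delta\cE(\mu)+\epsilon+CA\delta,
\]
where the value $s=t$ is allowed in both limits. So $U(\cdot,\mu)$ is continuous, and the extension exists by density.
\end{proof}

\begin{cor}
Let $U_1,U_2$ be viscosity solutions for Hamiltonians $H_1,H_2$ satisfying \eqref{A:H}, with the same $\Phi$ and $\cF$ and the same $M$-Lipschitz terminal datum. If $|H_1-H_2|\le\epsilon\rho(1+|p|^2)$, then $|U_1-U_2|\le C\epsilon$.
\end{cor}

\begin{proof}
A $(\delta,A)$-subsolution for one Hamiltonian is a $(\delta,A+\epsilon/\delta)$-subsolution for the other. Apply Proposition \ref{P:core} and let $\delta\to0$.
\end{proof}

\section{Existence of solutions and optimal control}\label{sec:exist}

\subsection{Perron's method}

\begin{proof}[Proof of Theorem \ref{T:existence}]
In view of Theorem \ref{T:comparison} and Corollary \ref{C:reg}, it remains to construct a solution. Let $\cS$ be the set of bounded functions $V$ on $\cD$ such that $V^*(T,\cdot)\le\cG$ and $(V-\delta\cE)^*$ is a $(\delta,A_0)$-subsolution for every $\delta\le\delta_0$. Put $U:=\sup_{V\in\cS}V$.

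\emph{Step 1: The terminal condition.} Let $\cG_-\le\cG\le\cG_+$ be test functions independent of time. For large $B$, Remark \ref{R:consistent} shows that $\cG_--B(T-t)$ belongs to $\cS$ and that $\cG_++B(T-t)$ is a supersolution. By Theorem \ref{T:comparison},
\[
\cG_--B(T-t)\le U\le\cG_++B(T-t).
\]
Since $\cG_\pm$ can be taken uniformly close to $\cG$, the function $U$ is bounded and $U^*(T,\cdot)=U_*(T,\cdot)=\cG$.

\emph{Step 2: The subsolution property.} Let $\delta\le\delta_0$ and $u=(U-\delta\cE)^*$. Suppose that $u-\Psi$ has a finite strict maximum at $(t_0,\mu_0)$, with $t_0<T$. There are $V_n\in\cS$ and points converging to $(t_0,\mu_0)$ along which $V_n-\delta\cE\to u(t_0,\mu_0)$. Since $(V_n-\delta\cE)^*\le u$, the maximum points of $(V_n-\delta\cE)^*-\Psi$ converge to $(t_0,\mu_0)$. The subsolution inequality holds at these points and passes to the limit by Lemma \ref{L:lsc}. Thus $U\in\cS$.

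\emph{Step 3: The supersolution property.} Let $\delta\le\delta_0$. Suppose that $(U+\delta\cE)_*-\Psi$ has a strict minimum, equal to zero, at $(t_0,\mu_0)$ with $t_0<T$, and that
\begin{equation}\label{eq:fail}
-\del_t\Psi+\cH^+_{\delta,A_0}(\mu,\del_\mu\Psi)<0
\end{equation}
at that point. By Lemma \ref{L:lsc}, \eqref{eq:fail} holds in an open neighborhood $\cN$ whose closure does not meet $\{t=T\}$. For some $\eta>0$, we have $U+\delta\cE-\Psi\ge2\eta$ on $\cD\setminus\cN$. The function
\[
V:=\max\{U,\ \Psi-\delta\cE+\eta\}
\]
is bounded, equals $U$ outside $\cN$, and exceeds $U$ somewhere. We obtain a contradiction by showing that $V\in\cS$.

Let $\delta'\le\delta_0$. Then
\[
(V-\delta'\cE)^*=\max\bigl\{(U-\delta'\cE)^*,\ \Psi-(\delta+\delta')\cE+\eta\bigr\}.
\]
Suppose that $(V-\delta'\cE)^*-\Psi'$ has a maximum at $(t,\mu)$, with $t<T$. If the first entry is the larger one there, or if the two are equal, Step 2 gives the required inequality. Otherwise $(t,\mu)\in\cN$, and it maximizes $\Psi-\Psi'-(\delta+\delta')\cE$. In particular $\del_t\Psi\le\del_t\Psi'$. By Lemma \ref{L:entropy}(a), $\mu$ is smooth with values in $(0,R)$, and
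\[
\del_\mu\Psi'+\delta'\zeta=\del_\mu\Psi-\delta\zeta,\qquad\zeta=\nabla\mathsf s'(\mu).
\]
The two inequalities of Lemma \ref{L:entropy}(b) now give
\[
-\del_t\Psi'+\cH^-_{\delta',A_0}(\mu,\del_\mu\Psi')\le-\del_t\Psi+\cH(\mu,\del_\mu\Psi-\delta\zeta)\le-\del_t\Psi+\cH^+_{\delta,A_0}(\mu,\del_\mu\Psi)<0.\qedhere
\]
\end{proof}

\subsection{The value function}

\begin{proof}[Proof of Theorem \ref{T:control}]
Along an admissible pair $(\mu,j)$, every test function is absolutely continuous in time, with
\begin{equation}\label{eq:chain}
\frac d{ds}\Psi(s,\mu_s)=\del_t\Psi+\int\bigl[\Phi(\mu_s)\dv\del_\mu\Psi+j_s\cdot\del_\mu\Psi\bigr]dx.
\end{equation}

\emph{Step 1: $U\le W$.} Fix an admissible pair of finite cost starting from $(t_0,\mu_0)\in\cD$. On the curve $\{(t,\mu_t):t_0\le t\le T\}$, set
\[
v(t,\mu_t):=\int_t^T\Bigl(\int\cL(x,\mu_s,j_s)dx+\cF(\mu_s)+\frac\delta{A_0}\cI(\mu_s)\Bigr)ds+\cG(\mu_T),
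\]
and set $v:=+\infty$ elsewhere. This function is lower semicontinuous. Suppose that $v-\Psi$ has a finite minimum at $(t,\mu_t)$, with $t<T$. By \eqref{eq:chain} and the inequality $-\cL-j\cdot p\le H$, for small $\tau>0$,
\[
\int_t^{t+\tau}\bigl[-\del_t\Psi+\cH^+_{\delta,A_0}(\mu_s,\del_\mu\Psi)\bigr](s,\mu_s)\,ds\ge0.
\]
Lemma \ref{L:lsc} shows that $v$ is a $(\delta,A_0)$-supersolution. Given $\epsilon>0$, choose $M$ with $\cG(\mu)-\cG(\nu)\le\epsilon+Md_1(\mu,\nu)$, and apply Proposition \ref{P:core} to $U-\delta\cE$ and $v$. Letting $\delta\to0$ and then $\epsilon\to0$, we see that $U(t_0,\mu_0)$ is at most the cost of the pair.

\emph{Step 2: Feedback trajectories.} Let $p$ be a smooth vector field and $(t,\nu)\in\cD$. We claim that there is an admissible pair starting from $(t,\nu)$ with $j_s=-\nabla_pH(x,\mu_s,p(x))$ and
\begin{equation}\label{eq:entineq}
\cE(\mu_s)-\cE(\nu)\le\int_t^s\cR_{A_0}(\mu_\tau,p)\,d\tau\quad\text{for }t\le s\le T.
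\end{equation}
Note that $|j|\le L\chi(\mu)(1+2|p|)$. Suppose first that $\nu$ is smooth with values in $(0,R)$. If $R<\infty$, the constants $0$ and $R$ solve the equation. If $R=\infty$, it is a Fokker--Planck equation with a bounded drift $j/\mu$. In either case solutions are a priori bounded, so there is a global smooth solution \cite[Chapter V]{LSU}, and it takes values in $(0,R)$. With $\zeta=\nabla\mathsf s'(\mu)$, the computation \eqref{eq:absorb} gives
\[
\frac d{ds}\cE(\mu_s)=\int\zeta\cdot(j-\nabla\Phi(\mu))\,dx\le\cR_{A_0}(\mu_s,p).
\]

For general $\nu$, start from $P_\epsilon\nu$, whose entropy is at most $\cE(\nu)$. The resulting curves have a modulus of continuity in $\cK$ depending only on $p$ and the data, and $\int\cI(\mu_s)ds$ is bounded. By \eqref{eq:Fisher2}, a subsequence converges in $C([t,T];\cK)$ and in $L^1((t,T)\times\Td)$. The limit solves the equation, has the same modulus, and satisfies \eqref{eq:entineq} by lower semicontinuity. Along these pairs,
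\begin{equation}\label{eq:Legendre}
\cL(x,\mu,j)=-j\cdot p-H(x,\mu,p).
\end{equation}
Taking $p=0$ and recalling Step 1, we see that $W$ is bounded on $\cD$ and that $W^*(T,\cdot)\le\cG$.

\emph{Step 3: $W\le U$.} By Theorem \ref{T:comparison}, it suffices to show that $W$ is a subsolution. Suppose that $(W-\delta\cE)^*-\Psi$ has a maximum, equal to zero, at $(t_0,\mu_0)$ with $t_0<T$. Let $p=\del_\mu\Psi(t_0,\mu_0)$. Choose $\tau_n\downarrow0$ and points $(t_n,\nu_n)\to(t_0,\mu_0)$ in $\cD$ at which $W-\delta\cE-\Psi\ge-\tau_n^2$. Let $(\mu^n,j^n)$ be the pair from Step 2 starting at $(t_n,\nu_n)$.

Admissible pairs can be concatenated, and $W\le\Psi+\delta\cE$. Together with \eqref{eq:entineq}, this gives
\[
-\tau_n^2\le\int_{t_n}^{t_n+\tau_n}\Bigl(\int\cL(x,\mu^n_s,j^n_s)dx+\cF(\mu^n_s)+\frac d{ds}\Psi(s,\mu^n_s)+\delta\cR_{A_0}(\mu^n_s,p)\Bigr)ds.
\]
On these intervals, $(s,\mu^n_s)\to(t_0,\mu_0)$ uniformly, and $\|j^n_s\|_1$ is bounded. Hence \eqref{eq:chain} and \eqref{eq:Legendre} yield
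\[
-\del_t\Psi(t_0,\mu_0)+\frac1{\tau_n}\int_{t_n}^{t_n+\tau_n}\cH^-_{\delta,A_0}(\mu^n_s,p)\,ds\le o(1).
\]
We conclude with Lemma \ref{L:lsc}.
\end{proof}

\section{Convergence of the particle system}\label{sec:conv}

In this section $R=\infty$ and $H$ is given by \eqref{eq:Heff}. We first check \eqref{A:H}. Only the second inequality, for $\gamma<\infty$, needs an argument. If $\rho'<\rho$, we can write $Z_\rho=Z_{\rho'}+Z'$, where $Z'\ge0$ is independent of $Z_{\rho'}$ and has mean $\rho-\rho'$. By \eqref{A:h},
\[
|\E h(x,Z_\rho,p)-\E h(x,Z_{\rho'},p)|\le L(1+|p|^2)(\rho-\rho')\,\E\frac1{1+Z_{\rho'}}.
\]
The variable $Z_{\rho'}$ has mean at least $\rho'$ and variance at most $C\rho'$. Chebyshev's inequality bounds the last expectation by $C/(1+\rho')$, and \eqref{A:H} follows.

\subsection{Local equilibrium}
We use two classical facts. First, the uniform measure on a cube of side $\lambda$ satisfies $\operatorname{Ent}(f)\le C\lambda^2\E\bigl[|\nabla f|^2/f\bigr]$, with $C$ independent of the dimension \cite[Chapter 5]{BGL}. Second, suppose that $\Theta$ is a function of $N$ independent variables and changes by at most $C/N$ when one of them is changed. Then $\log\E e^{\theta N(\Theta-\E\Theta)}\le C^2\theta^2N$ for all $\theta\in\R$ \cite{McD}.

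\begin{lem}\label{L:local}
Let $f_N$ be positive $C^1$ probability densities on $(\Td)^N$, for $N$ in some subsequence, and write $\E_N$ for the corresponding expectations. Assume that $m_\bx\to\mu$ in probability and that $I_N:=N^{-1}\E_N|\nabla\log f_N|^2$ is bounded. Then $\cI(\mu)\le\liminf I_N$. Moreover, for every continuous vector field $p$,
\[
\E_N\Theta_N\to\int H(x,\mu(x),p(x))\,dx,\qquad\text{where }\Theta_N(\bx):=\frac1N\sum_{i=1}^Nh(x_i,\rho_i(\bx),p(x_i)).
\]
\end{lem}

\begin{proof}
Integration by parts gives $\E_N\int(-2\dv\xi-|\xi|^2)dm_\bx\le I_N$ for every smooth $\xi$. The first claim follows from \eqref{eq:Fisher}. In particular, $\mu$ has a density.

\emph{Step 1: Bounded differences.} Fix $j$. For $i\ne j$, let $\rho_i^j$ be $\rho_i$ with the $j$-th term removed, so that it does not depend on $x_j$. By \eqref{A:h},
\[
\bigl|h(x_i,\rho_i,p(x_i))-h(x_i,\rho_i^j,p(x_i))\bigr|\le C\,\frac{\mathbf 1_{\{|x_i-x_j|\le\epsilon_N\}}}{\sum_{l\ne j}K((x_i-x_l)/\epsilon_N)}.
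\]
Choose $c>0$ with $K\ge K(0)/2$ on $B_c$. Split the closed ball of radius $\epsilon_N$ about $x_j$ into a bounded number of sets of diameter less than $c\epsilon_N$. If one of them contains $k$ particles other than $j$, the denominator is at least $kK(0)/2$ for each of these particles. The sum over $i\ne j$ of the right side is therefore bounded. The $j$-th term of the sum defining $\Theta_N$ is bounded as well. So $\Theta_N$ changes by at most $C/N$ when $x_j$ is changed.

\emph{Step 2: Averaging over cubes.} Partition $\Td$ into cubes of side $\lambda$, with $1/\lambda$ an integer. This induces a partition of $(\Td)^N$ into cubes. Let $\bar f_N$ and $\bar\Theta_N$ be the averages of $f_N$ and $\Theta_N$ over the cubes of the latter partition. Summing the logarithmic Sobolev inequality over these cubes gives
\[
\int f_N\log(f_N/\bar f_N)\,d\bx\le C\lambda^2NI_N.
\]
The coordinates are independent under the uniform measure on each cube. By the entropy inequality and Step 1,
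\[
\pm\lambda N\,\E_N(\Theta_N-\bar\Theta_N)\le\int f_N\log\frac{f_N}{\bar f_N}\,d\bx+\log\int e^{\pm\lambda N(\Theta_N-\bar\Theta_N)}\bar f_N\,d\bx\le C\lambda^2N.
\]
Thus $|\E_N(\Theta_N-\bar\Theta_N)|\le C\lambda$.

\emph{Step 3: The limit.} Let $\mu_\lambda$ be the average of $\mu$ over the cubes $Q\subset\Td$. The function $\bar\Theta_N$ depends only on the numbers $n_Q$ of particles in these cubes. It is the mean of $\Theta_N$ when $n_Q$ particles are placed independently and uniformly in each $Q$.

Suppose that $n_Q/N\to\mu(Q)$ for all $Q$, and condition one particle to sit at an interior point $x$ of its cube. The corresponding $\rho_i$ converges in law to $Z_{\mu_\lambda(x)}$. For $\gamma<\infty$ this is the Poisson limit theorem. For $\gamma=\infty$, its mean tends to $\mu_\lambda(x)$ and its variance is $O((N\epsilon_N^d)^{-1})$. By bounded convergence, $\bar\Theta_N\to\int H(x,\mu_\lambda,p)dx$.

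Under $f_N$ we have $n_Q/N\to\mu(Q)$ in probability, since $\mu(\del Q)=0$. So $\E_N\bar\Theta_N$ has the same limit. Finally let $\lambda\to0$, and use \eqref{A:H} and the convergence $\mu_\lambda\to\mu$ in $L^1$.
\end{proof}

\subsection{Proof of the convergence theorem}

\begin{proof}[Proof of Theorem \ref{T:conv}]
The assumptions and Definition \ref{D:sol} are unchanged if we replace $V^N$, $U$, $\cF$, $\cG$ and $h(x,\rho,p)$ by $-V^N$, $-U$, $-\cF$, $-\cG$ and $-h(x,\rho,-p)$. By compactness, it is therefore enough to show that
\begin{equation}\label{eq:limsup}
\limsup V^N(t_N,\bx^N)\le U(t,\mu)\quad\text{whenever }(t_N,m_{\bx^N})\to(t,\mu),
\end{equation}
along any subsequence.

\emph{Step 1: A short time estimate.} Let $B=L+\max|\cF|$. The maximum principle gives $|V^N|\le\max|\cG|+BT$. By \eqref{A:h}, the function $w=\exp(LN(V^N+Bt))$ satisfies $\del_tw+\Delta w\ge0$. Let $\mathbf Y=\bx+\sqrt2\,\mathbf B_\tau$, where $\mathbf B$ is a standard Brownian motion in $\R^{Nd}$. Then
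\[
V^N(t,\bx)\le B\tau+\frac1{LN}\log\E\,e^{LNV^N(t+\tau,\mathbf Y)}\quad\text{if }t+\tau\le T.
\]
Since $\E e^{|\mathbf B_\tau|^2/4\tau}=2^{Nd/2}$, the event $\{d_1(m_{\mathbf Y},m_\bx)>\eta\}$ has probability at most $2^{Nd/2}e^{-N\eta^2/8\tau}$. As $V^N$ is bounded, there is $\tau(\eta)>0$, independent of $N$, such that this event carries at most half of the expectation when $\tau\le\tau(\eta)$. For such $\tau$,
\begin{equation}\label{eq:short}
V^N(t,\bx)\le B\tau+\frac{\log2}{LN}+\frac1{LN}\log\E\Bigl[e^{LNV^N(t+\tau,\mathbf Y)}\mathbf 1_{\{d_1(m_{\mathbf Y},m_\bx)\le\eta\}}\Bigr].
\end{equation}
Taking $\tau=T-t$ proves \eqref{eq:limsup} when the limiting time is $T$.

\emph{Step 2: A penalized upper limit.} Fix $0<\delta\le1/(4L)$. For a Borel set $\cC\subset[0,T]\times\cP(\Td)$ and a continuous function $\Psi$, let
\[
\Lambda_N(\cC,\Psi):=\sup_{s\in[0,T]}\frac\delta N\log\int\mathbf 1_\cC(s,m_\bx)\,e^{N(V^N(s,\bx)-\Psi(s,m_\bx))/\delta}\,d\bx.
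\]
Define
\[
u_\delta(t,\mu):=\inf_\cN\ \limsup_{N\to\infty}\Lambda_N(\cN,0),
\]
where $\cN$ runs over the open neighborhoods of $(t,\mu)$. This function is upper semicontinuous and bounded above, and $u_\delta(T,\cdot)\le\cG$ by Step 1. Covering a compact set $\cC$ by finitely many small neighborhoods gives
\begin{equation}\label{eq:Laplace}
\limsup_{N\to\infty}\Lambda_N(\cC,\Psi)\le\max_\cC(u_\delta-\Psi).
\end{equation}
When $\cC$ is the whole space, the reverse inequality follows directly from the definition of $u_\delta$.

\emph{Step 3: $u_\delta$ is a $(\delta,A)$-subsolution for $A=2+2L^2$.} Let $\Psi$ be a test function such that $u_\delta-\Psi$ has a strict maximum, equal to zero, at $(t_0,\mu_0)$ with $t_0<T$. Write $\Psi^N(s,\bx)=\Psi(s,m_\bx)$, and let $s_N$ maximize
\[
S_N(s):=\frac\delta N\log\int e^{N(V^N-\Psi^N)(s,\bx)/\delta}\,d\bx.
\]
By Step 2, $S_N(s_N)\to0$ along a subsequence. Let $f_N$ be the probability density proportional to $e^{N(V^N-\Psi^N)(s_N,\cdot)/\delta}$. Apply \eqref{eq:Laplace} to the complement of any open neighborhood of $(t_0,\mu_0)$. We find that $s_N\to t_0$, and that $m_\bx\to\mu_0$ in probability under $f_N$. For large $N$ we thus have $s_N<T$ and
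\[
\E_N\bigl[\del_tV^N-\del_t\Psi^N\bigr]=S_N'(s_N)\le0.
\]

Put $p^N=\del_\mu\Psi(s_N,m_\bx)$ and $\zeta_i=\nabla_{x_i}\log f_N$. Then $N\nabla_{x_i}V^N=p^N(x_i)+\delta\zeta_i$. Integrating by parts, and using the bound on the second derivative of $\psi$ on the compact set $[0,T]\times P_1\cK$,
\[
-\E_N\Delta V^N=-\E_N\Delta\Psi^N+\delta I_N=-\E_N\int\dv p^Ndm_\bx+\delta I_N+O(1/N).
\]
By \eqref{A:h} and the choice of $\delta$, for all $x,\rho,p,\zeta$,
\[
h(x,\rho,p+\delta\zeta)\ge h(x,\rho,p)-2L^2\delta(1+|p|^2)-\frac\delta2|\zeta|^2.
\]
The fields $p^N$ are bounded in $C^1$, and converge in $C^1$ to $p:=\del_\mu\Psi(t_0,\mu_0)$ in probability. Integrating \eqref{eq:N} at time $s_N$ against $f_N$, we arrive at
\[
-\del_t\Psi(t_0,\mu_0)-\int\dv p\,d\mu_0+\E_N\Theta_N-\cF(\mu_0)+\frac\delta2I_N\le2L^2\delta\int(1+|p|^2)d\mu_0+o(1).
\]
In particular $I_N$ is bounded. Lemma \ref{L:local} now gives the subsolution inequality.

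\emph{Step 4: Conclusion.} Apply Proposition \ref{P:core} to $u_\delta$ and $U+\delta\cE$, increasing $A$ if necessary. For every $\epsilon>0$ and all small $\delta$,
\[
u_\delta(t,\mu)\le U(t,\nu)+\delta\cE(\nu)+\epsilon+C_\epsilon\bigl(d_1(\mu,\nu)+\delta\bigr).
\]
Take $\nu=P_\tau\mu$, whose entropy is bounded in terms of $\tau$ alone. Let $\delta\to0$, then $\tau\to0$, and then $\epsilon\to0$. Since $U$ is uniformly continuous,
\begin{equation}\label{eq:udelta}
\limsup_{\delta\to0}\ \sup\,(u_\delta-U)\le0.
\end{equation}

Now let $(t_N,m_{\bx^N})\to(t,\mu)$ with $t<T$. Fix $\eta>0$ and $0<\tau<\min(\tau(\eta),T-t)$. By H\"older's inequality, \eqref{eq:short} remains true if $L$ is replaced by $1/\delta$ in its last term. The density of $\mathbf Y$ is at most $C_\tau^N$. So \eqref{eq:Laplace} gives
\[
\limsup V^N(t_N,\bx^N)\le B\tau+\delta\log C_\tau+\max\bigl\{u_\delta(s,\nu):|s-t|\le2\tau,\ d_1(\nu,\mu)\le2\eta\bigr\}.
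\]
Let $\delta\to0$, using \eqref{eq:udelta}, and then let $\tau\to0$ and $\eta\to0$. This proves \eqref{eq:limsup}.
\end{proof}

\end{document}
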